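# The Lifshitz law for the planar Ising model up to logarithms, and polynomial mixing at the discontinuous Potts transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every temperature below criticality, Glauber dynamics for the Ising model on an $n\times n$ box with plus boundary condition mixes in time $O(n^2\log^4 n)$. This establishes the diffusive time scale predicted by Lifshitz, up to logarithms. The best previous bound was $n^{C_\beta}$, with an unspecified exponent. We also prove that, for every $q>4$, the critical random-cluster and Swendsen–Wang dynamics mix in polynomial time under free or wired boundary conditions, as conjectured by Gheissari and Lubetzky.

## 1. Results

Let $\Lambda_n=\{1,\dots,n\}^2$. "The dynamics" means the continuous-time heat-bath chain in which each site is updated at rate one. Its worst-case total variation distance from equilibrium is $d(t)$, and $t_{\rm mix}=\inf\{t:d(t)\le 1/4\}$. Constants $c,C>0$ depend only on $\beta$ or $q$.

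### The Ising model

The Ising measure has weights $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$. Take $\beta>\beta_c$ and plus boundary condition on $\Lambda_n$. The *Lifshitz law* [Li, HF] predicts that $t_{\rm mix}$ is of order $n^2$. The previous upper bounds are as follows.

| Bound | Range | Source |
|---|---|---|
| $\exp(n^{1/2+o(1)})$ | large $\beta$ | Martinelli [Ma] |
| $\exp(n^{o(1)})$ | large $\beta$ | Martinelli–Toninelli [MT] |
| $n^{O(\log n)}$ | $\beta>\beta_c$ | Lubetzky–Martinelli–Sly–Toninelli [LMST] |
| $n^{C_\beta}$ | $\beta>\beta_c$ | Ganguly–Gheissari [GG], November 2026 |

An upper bound with exponent $2$ was known when the temperature is zero or vanishes with $n$ [CMST].

**Theorem 1.** *Let $\beta>\beta_c$ and $n\ge2$. For every $\Lambda\subset\Lambda_n$, the dynamics on $\Lambda$ with plus boundary condition satisfies*
$$t_{\rm mix}\le Cn^2\log^4 n .$$
*For $\Lambda=\Lambda_n$ also $t_{\rm mix}\ge cn^2/\log^6n$, so $t_{\rm mix}=n^{2+o(1)}$.*

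The new result is the upper bound. The lower bound is essentially due to Bodineau and Martinelli [BM], who treat the log-Sobolev constant. We include a short proof for the mixing time.

The main step holds at all temperatures. Order $\mathbb Z^2$ coordinatewise. A *skew domain* is a partition $\mathbb Z^2=V_+\sqcup D\sqcup V_-$ in which $D$ is finite, $V_+$ is a down-set and $V_-$ is an up-set. Its boundary condition is plus on $V_+$ and minus on $V_-$. Let $h(D)$ be the largest size of a chain in $D$.

**Theorem 2.** *For every $\beta\ge0$ and every nonempty skew domain,*
$$d(t)\le |D|\,2^{-\lfloor t/t_D\rfloor},\qquad t_D=C\,h(D)\,|D|\log(2|D|).$$

### The Potts model

For $q>4$ the random-cluster model has a discontinuous transition at $p_c=\sqrt q/(1+\sqrt q)$ [DGHMT]. Gheissari and Lubetzky [GL1] showed that mixing at $p_c$ is exponentially slow on the torus. For free or monochromatic boundary conditions and sufficiently large $q$ they proved the bound $\exp(n^{o(1)})$, and they conjectured a polynomial bound (see [GL2, §1]). I know of no later improvement.

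**Theorem 3.** *Let $q>4$ be real, $p=p_c(q)$ and $n\geq2$. The random-cluster dynamics has $t_{\rm mix}\le Cn^3\log n$ on every subgraph of $\Lambda_n$ with free boundary condition, and on $\Lambda_n$ with wired boundary condition. For integer $q\ge5$, critical Swendsen–Wang dynamics on $\Lambda_n$ with free or monochromatic boundary condition mixes in $O(n^7\log n)$ steps.*

### Method and credit

A related argument appears in the work of Dober, Glazman and Ott on wetting in the Potts model [DGO, §3.3], which builds on [IOVW]. Their key idea is that the interaction between interfaces need not be computed. In a positively associated representation, an explored extremal path acts as an extremal boundary condition, so its effect has a definite sign. Our argument resembles theirs in two ways.

1. An exact conservation law writes the total force between an interface and the walls around it as a sum of local mean-zero terms. By positive association, all contributions to this force have the same sign, so a bound on their sum bounds each of them. This gives Theorem 2 and the core of Theorem 3.
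2. The exploration of an extremal path can be carried out inside the running dynamics (Lemma 2.3). This lets us restart in a smaller domain with a pure boundary condition.

The conservation laws are infinitesimal forms of the star–triangle relation, in the spirit of the lattice stress tensor of [CGS]. We verify them directly. Shrinking a droplet by removing thin caps follows [CMST, CMT]. Interpolating between domains one site at a time also appears in [GG]. The reduction to boxes of polylogarithmic size is in the spirit of [GS].

## 2. Monotone systems

A *monotone system* is a probability measure $\pi$ on $\{-,+\}^V$, with $V$ finite, such that $\pi(\sigma_x=+\mid\text{other spins})$ is increasing in the other spins and lies in $[\varepsilon,1-\varepsilon]$. Such measures satisfy the FKG inequality, and conditioning on some spins gives another monotone system. Both of our models are monotone, with $\varepsilon$ depending only on $\beta$ or $q$. In the random-cluster model the sites are edges, and plus means open.

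The generator is $\mathcal L=\sum_x(E_x-I)$, where $E_x$ is conditional expectation given the spins other than $\sigma_x$. Let $P_t=e^{t\mathcal L}$, and let $P^U_t$ be the semigroup that updates only the sites of $U$. Put
$$\nabla_xf=f(\sigma^{x,+})-f(\sigma^{x,-}),\qquad \operatorname{osc}f=\max f-\min f.$$
Write $\oplus,\ominus$ for the two constant configurations. The monotone coupling shows that $P_t$ preserves increasing functions and that
$$d(t)\le\sum_x\operatorname{osc}\big(P_t\mathbf 1_{\sigma_x=+}\big).\tag{2.1}$$
We also use the standard bound $d(k\,t_{\rm mix})\le2^{-k}$.

The censoring theorem of Peres and Winkler [PW] says the following. If $\nu/\pi$ is increasing, for instance if $\nu=\delta_\oplus$, then $\nu P_t/\pi$ is increasing. Moreover $\nu P_tf\le\nu P_t^Uf$ for every increasing $f$ and every deterministic set $U$.

**Lemma 2.1.** *Let $f$ be increasing, and let $\mu$ be $\pi$ conditioned on all spins of a set $S$ being plus. Then $\mu(\nabla_xf)\le\varepsilon^{-2}\|\mathcal Lf\|_\infty$ for every $x\notin S$.*

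*Proof.* Let $\mu'=\mu(\cdot\mid\sigma_x=+)$. For $y\notin S\cup\{x\}$ we have $\mu'(E_yf-f)=0$. For $y\in S\cup\{x\}$ we have $E_yf-f\le-\varepsilon\nabla_yf\le0$ on the support of $\mu'$. Hence
$$-\|\mathcal Lf\|_\infty\le\mu'(\mathcal Lf)\le-\varepsilon\,\mu'(\nabla_xf).$$
Since $\nabla_xf\ge0$ does not depend on $\sigma_x$, we have $\mu'(\nabla_xf)\ge\mu(\mathbf 1_{\sigma_x=+}\nabla_xf)\ge\varepsilon\,\mu(\nabla_xf)$. ∎

**Lemma 2.2.** *Suppose that $f(\oplus)-\pi(f)\le K\|\mathcal Lf\|_\infty$ for all increasing $f$.*

*(a) Then $\|\delta_\oplus P_t-\pi\|_{\rm TV}\le K/t$.*

*(b) If also $\pi(f)-f(\ominus)\le K\|\mathcal Lf\|_\infty$ for all increasing $f$, then $d(t)\le|V|\,2^{-\lfloor t/(4K)\rfloor}$.*

*Proof.* Let $g$ be increasing and put $f=\int_0^tP_sg\,ds$. Then $f$ is increasing, and $\mathcal Lf=P_tg-g$ has norm at most $\operatorname{osc}g$. The quantity $P_sg(\oplus)=\max P_sg$ is nonincreasing in $s$, so
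$$t\,\big(P_tg(\oplus)-\pi(g)\big)\le f(\oplus)-\pi(f)\le K\operatorname{osc}g .$$
The density of $\delta_\oplus P_t$ is increasing, so its total variation distance from $\pi$ is attained on an increasing event. This proves (a).

For (b), add the symmetric bound to get $\operatorname{osc}P_{4K}g\le\frac12\operatorname{osc}g$. Iterate and use (2.1). ∎

An *exploration* reveals spins one at a time. It chooses the next site, or stops, as a function of the spins revealed so far. Let $U(\sigma)$ be the set it leaves unrevealed.

**Lemma 2.3 (censoring after an exploration).** *If $\nu/\pi$ and $f$ are increasing, then for every exploration*
$$\nu P_tf\le\sum_\sigma\nu(\sigma)\,\big(P_t^{U(\sigma)}f\big)(\sigma).$$

*Proof.* Induct on $|V|$. There is nothing to prove if the exploration stops at once. Otherwise its first site $x$ is deterministic, and the censoring theorem gives
$$\nu P_tf\le\sum_{s=\pm}\nu(\sigma_x=s)\;\nu(\cdot\mid\sigma_x=s)\,P_t^{V\setminus\{x\}}f .$$
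On $\{\sigma_x=s\}$, the semigroup $P_t^{V\setminus\{x\}}$ is the dynamics of the monotone system $\pi(\cdot\mid\sigma_x=s)$. The law $\nu(\cdot\mid\sigma_x=s)$ has increasing density with respect to this system. Apply the induction hypothesis to the rest of the exploration. ∎

### Pure boundary conditions

By spin-flip symmetry we prove Theorem 1 for the minus boundary condition. In either model, let $\pi_U$ be the measure on a finite set $U$ of sites with all other sites minus. For the random-cluster model this is the free measure. Both $\pi_U$ and its dynamics increase with $U$.

Vertices are adjacent if they are nearest neighbours, and edges are adjacent if they share an endpoint. A *cluster* is a maximal connected set of plus sites. Sizes of clusters are measured in the sup norm, with edges identified with their midpoints.

To *explore from* $S\subset U$, reveal $S$, and then repeatedly reveal any site adjacent to a revealed plus. The revealed plus sites form exactly the clusters meeting $S$. The unrevealed set $U'\subset U\setminus S$ has only minus neighbours. Thus the dynamics censored to $U'$ is the dynamics of $\pi_{U'}$, and it never changes or enlarges a revealed cluster.

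Put $r=\lceil\log^2n\rceil$ and define two increasing events:

- $A_z$: the site $z$ lies in a cluster that reaches distance $r$ from $z$;
- $\mathcal A$: some cluster has diameter at least $2r$.

Every site $z$ in a cluster of diameter at least $2r$ satisfies $A_z$. Let $\mathsf T(n)$ be the largest mixing time of $\pi_U$ over all $U$ contained in $\Lambda_n$.

**Lemma 2.4.** *Let $n$ be large and let $U$ be contained in $\Lambda_n$. Suppose that $\nu/\pi_U$ is increasing and $\nu(\mathcal A)\le n^{-6}$. Under the monotone coupling, the chains started from $\nu$ and from $\ominus$ agree at time $t_1=C\,\mathsf T(5r)\log n$ with probability at least $1-6n^{-4}$.*

*Proof.* Fix $z\in U$, and let $B$ be the set of sites of $U$ within distance $2r$ of $z$. Choose $C$ so that $d(t_1)\le n^{-6}$ for every $\pi_{U'}$ with $U'\subset B$.

Explore from $U\setminus B$. If $z$ is revealed to be plus, then $\mathcal A$ occurs. If $z$ is unrevealed, it evolves under the dynamics of $\pi_{U'}$ for some $U'\subset B$. Lemma 2.3 gives
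$$\nu P_{t_1}(\sigma_z=+)\le\pi_B(\sigma_z=+)+2n^{-6}.$$
The chain started from $\ominus$ dominates the dynamics of $\pi_B$ started from $\ominus$, so
$$\delta_\ominus P_{t_1}(\sigma_z=+)\ge\pi_B(\sigma_z=+)-n^{-6}.$$
Subtract, and sum over the at most $2n^2$ sites. ∎

## 3. Proof of Theorem 2

Let $\mu$ be the Ising measure of a skew domain $V_+\sqcup D\sqcup V_-$. Put $\theta=\tanh2\beta<1$.

**Step 1: a conservation law.** For $w\in\mathbb Z^2$ define
$$u_w=\sigma_{w-e_1}+\sigma_{w-e_2},\qquad v_w=\sigma_{w+e_1}+\sigma_{w+e_2},$$
$$M_w=(u_w-v_w)\big(\sigma_w-\tanh(\beta(u_w+v_w))\big).$$
For $w\in D$ the last factor is $\sigma_w-E_w\sigma_w$. Hence $\mu(M_w)=0$, and for increasing $f$,
$$\mu(fM_w)=\tfrac12\,\mu\Big((u_w-v_w)\big(1-(E_w\sigma_w)^2\big)\nabla_wf\Big)\le2\mu(\nabla_wf).\tag{3.1}$$

If $u_w\ne v_w$, then $u_w+v_w\in\{0,\pm2\}$, so $\tanh(\beta(u_w+v_w))=\frac\theta2(u_w+v_w)$. Therefore, in all cases,
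$$M_w=\sum_{i=1}^2\big(\sigma_{w-e_i}\sigma_w-\sigma_w\sigma_{w+e_i}\big)-\theta\big(\sigma_{w-e_1}\sigma_{w-e_2}-\sigma_{w+e_2}\sigma_{w+e_1}\big).$$
The three differences telescope in the directions $e_1$, $e_2$ and $e_1+e_2$. So the sum of $M_w$ over a large square does not depend on the spins in $D$. Writing $\partial D$ for the exterior vertex boundary, we obtain
$$\sum_{w\in D}M_w=\text{const}+\sum_{w\in\partial D}(-M_w).\tag{3.2}$$

**Step 2: both walls contribute with the same sign.**

- If $w\in V_+$, then $\sigma_w=1$ and $u_w=2$. For $v_w=-2,0,2$, the values of $-M_w$ are $-4,\ -2(1-\theta),\ 0$.
- If $w\in V_-$, then $\sigma_w=-1$ and $v_w=-2$. For $u_w=-2,0,2$, the values of $-M_w$ are $0,\ 2(1-\theta),\ 4$.

In both cases $-M_w-(1-\theta)\sum_{y\in D,\,y\sim w}\sigma_y$ is increasing. Every minimal element of $D$ has a neighbour in $\partial D$. Take the covariance of (3.2) with an increasing $f$. By FKG and (3.1),
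$$\sum_{y\text{ minimal in }D}\operatorname{Cov}_\mu(f,\sigma_y)\le\frac2{1-\theta}\sum_{w\in D}\mu(\nabla_wf).\tag{3.3}$$

**Step 3: sweeping the domain.** Now let $\pi$ be the measure of the given skew domain. Let $f$ be increasing and put $\delta=\|\mathcal Lf\|_\infty$. We move the sites of $D$ into $V_+$ one at a time, always taking a minimal remaining site. Each intermediate measure $\mu$ belongs to a skew domain, and equals $\pi$ conditioned on some spins being plus. By Lemma 2.1, the right side of (3.3) is always at most $C|D|\delta$.

Moving $y$ increases the expectation of $f$ by
$$\frac{\operatorname{Cov}_\mu(f,\sigma_y)}{2\mu(\sigma_y=+)}\le C\operatorname{Cov}_\mu(f,\sigma_y).$$

Proceed in rounds. A round moves all the sites that were minimal at its start. When $m$ of them remain, (3.3) lets us choose one that costs at most $C|D|\delta/m$. So a round costs at most $C|D|\log(2|D|)\,\delta$.

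Each round shortens the longest chain by one. After $h(D)$ rounds all spins are plus, so
$$f(\oplus)-\pi(f)\le Ch(D)|D|\log(2|D|)\,\delta .$$
Reflecting $\mathbb Z^2$ through the origin and flipping all spins gives the same bound for $\pi(f)-f(\ominus)$. Lemma 2.2(b) completes the proof. ∎

## 4. An equilibrium estimate

Fix $\beta>\beta_c$. We use the following known facts.

**(E1)** In the Edwards–Sokal coupling for $\pi_U$, spins are constant on open components, and the dual random-cluster configuration is subcritical. A given dual vertex is dual-connected to distance $k$ with probability at most $Ce^{-ck}$, even conditionally on the edges farther than $k$ from it [DRT].

The outer boundary of a plus cluster is a dual-open circuit. A union bound therefore gives, uniformly in $U$ and $z$,
$$\pi_U(z\text{ lies in a cluster reaching distance }k)\le Ce^{-ck}.\tag{4.1}$$

**(E2)** Let $G$ be the two-point function of the dual lattice at the dual inverse temperature $\beta^*$, and let $\tau$ be the surface tension, which is a norm. With $|\cdot|$ the Euclidean norm [CIV, PV],
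$$c(1+|x-y|)^{-1/2}e^{-\tau(x-y)}\le G(x,y)\le e^{-\tau(x-y)},$$
$$\tau(x)+\tau(y)-\tau(x+y)\ge c\,(|x|+|y|-|x+y|).$$
Consequently, if $y$ is at distance at least $s$ from the segment $[x,x']$, elementary geometry gives
$$G(x,y)G(y,x')\le e^{-\tau(x-x')}\exp\big(-c\min\{s,\ s^2/|x-x'|\}\big).\tag{4.2}$$

**(E3)** Let $\Delta$ be a finite set whose unit squares form a topological disc. Let $\Delta^*$ be the graph formed by the sides of these squares, and let $G_\Delta$ be its free two-point function at $\beta^*$. Suppose a boundary condition on $\Delta$ changes sign at exactly two dual vertices $a,b$, and let $\gamma$ be the contour joining them. The random-line representation ([PV]; see also [LMST, §2]) gives
$$\mathbb P(y\in\gamma)\le\frac{G(a,y)G(y,b)}{G_\Delta(a,b)},\qquad G_\Delta(x,x')\ge G(x,x')-\sum_{y\in\partial\Delta^*}G(x,y)G(y,x').$$
Here $\partial\Delta^*$ is the set of vertices on the boundary of the disc. Griffiths' inequality gives $G_\Delta(x,x'')\ge G_\Delta(x,x')G_\Delta(x',x'')$.

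For a constant $\rho\ge1$, set
$$H=\rho\,n^{1/3}\log^{4/3}n,\qquad L=\lceil3\sqrt{nH}\rceil .$$
For large $n$,
$$H^2/L\ge\tfrac14\rho^{3/2}\log^2n,\qquad HL\le4\rho^{3/2}\,n\log^2n.\tag{4.3}$$

**Lemma 4.1.** *There is $\rho$ such that the following holds for all large $n$. Let $z\in\mathbb Z^2$ and $\alpha\in[\frac34,\frac54]^2$, and put*
$$\lambda(x)=\alpha\cdot(x-z)+H,\qquad\Delta=\{x\in\mathbb Z^2:\lambda(x)>0,\ x_1\le z_1+L,\ x_2\le z_2+L\}.$$
*Let $\mu$ be the Ising measure on a set $D\subset\Delta$, with plus spins on $\{\lambda\le0\}$ and minus spins elsewhere outside $D$. Then $\mu(A_z)\le n^{-10}$.*

*Proof.* The constants $c,C$ in this proof do not depend on $\rho$. Let $\mathcal C$ be the event that a plus path joins $z$ to $\{\lambda\le0\}$. Exploring the cluster of this half-plane leaves a minus boundary condition. So (4.1) gives $\mu(A_z)\le\mu(\mathcal C)+Ce^{-cr}$.

By monotonicity, it suffices to bound the probability of $\mathcal C$ for the measure on $\Delta$ in which an exterior site is plus exactly when $\lambda\le H/2$. The set $\Delta$ is a lattice right triangle of diameter at most $CL$. The boundary condition changes sign at two points $a,b$, one on each leg, where $\lambda=H/2+O(1)$.

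On $\mathcal C$, concatenate the plus path with the vertical segment going up from $z$. The resulting path joins the plus boundary to the minus boundary, so it crosses $\gamma$. The crossing must be on the vertical segment. Hence $\gamma$ contains one of $L+1$ specified dual vertices with $\lambda\ge H$. These are at distance at least $cH$ from $[a,b]$. By (E3) and (4.2),
$$\mu(\mathcal C)\le(L+1)\,e^{-cH^2/L}\,\frac{e^{-\tau(a-b)}}{G_\Delta(a,b)}.\tag{4.4}$$

To bound the denominator, mark the points of $[a,b]$ at distance $2^{-i}|a-b|$ from either end, for $i=1,2,\dots$. Stop when this distance first falls below $\log^2n$. Round the marked points to dual vertices. This cuts the segment into $O(\log n)$ pieces.

For each of the two end pieces, Griffiths' inequality along a shortest path gives $G_\Delta\ge e^{-C\log^2n}$.

Any other piece $[x,x']$ has length $s\ge c\log^2n$. It lies at distance at least $c\min\{s,H\}$ from $\partial\Delta^*$, because $[a,b]$ is uniformly transversal to both legs and has $\lambda=H/2+O(1)$. By (4.2) and (4.3),
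$$\sum_{y\in\partial\Delta^*}G(x,y)G(y,x')\le CL\,e^{-c\log^2n}\,e^{-\tau(x-x')}.$$
So (E2) and (E3) give $G_\Delta(x,x')\ge n^{-1}e^{-\tau(x-x')}$.

The $\tau$-lengths of the pieces sum to at most $\tau(a-b)+C\log n$. Multiplying the bounds gives
$$G_\Delta(a,b)\ge e^{-\tau(a-b)-C\log^2n}.$$
Insert this in (4.4), use (4.3), and take $\rho$ large. ∎

## 5. Proof of Theorem 1

### Upper bound

Fix $\rho$ as in Lemma 4.1 and take $n$ large. We push the plus droplet down the level sets of
$$\psi(x)=x_1+x_2+\frac{(x_1-x_2)^2}{8n}.$$
On $\Lambda_n$ we have $0<\psi\le3n$ and $\nabla\psi\in[\frac34,\frac54]^2$.

**Step 1: a thin cap mixes quickly.** For $z\in\Lambda_n$, put $\lambda(x)=\nabla\psi(z)\cdot(x-z)+H$ and
$$V_+=\{\lambda\le0\},\qquad D_z=\{\lambda>0,\ \psi\le\psi(z)+H\},\qquad V_-=\mathbb Z^2\setminus(V_+\cup D_z).$$
With $\zeta=(x_1-z_1)-(x_2-z_2)$ we have the identity
$$\psi(x)-\psi(z)=\lambda(x)-H+\zeta^2/(8n).$$
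So on $D_z$ we have $0<\lambda\le2H$ and $|\zeta|\le4\sqrt{nH}$. It follows that $|x_i-z_i|\le L$ on $D_z$, and that
$$|D_z|\le CHL,\qquad h(D_z)\le CH.$$

The set $V_+$ is a down-set. So is $V_+\cup D_z$, because $\psi$ increases in both coordinates near $D_z$. Thus we have a skew domain. By Theorem 2, its dynamics has $d(t_*)\le n^{-10}$ at a time
$$t_*=CH^2L\log^2n$$
that does not depend on $z$. Lemma 4.1 applies to its equilibrium measure.

Let $X^U$ denote the dynamics of $\pi_U$ started from $\oplus$. Suppose that $U\subset\Lambda_n\cap\{\psi\le s\}$, and that $z\in U$ has $\psi(z)>s-H$. Then $U\subset V_+\cup D_z$. So $X^U$ is dominated, on all of $\mathbb Z^2$, by the dynamics of $D_z$ started from $\oplus$. Therefore
$$\mathbb P(X^U_{t_*}\in A_z)\le2n^{-10}.\tag{5.1}$$

**Step 2: explore and restart.** Define
$$\Phi(s,t)=\max\big\{\mathbb P(X^U_t\in\mathcal A):U\subset\Lambda_n\cap\{\psi\le s\}\big\}.$$
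We claim that
$$\Phi(s,t_*+t)\le2n^{-8}+\Phi(s-H,t).\tag{5.2}$$

The law of $X^U_{t_*}$ has increasing density with respect to $\pi_U$. Explore this configuration from $U\cap\{\psi>s-H\}$, leaving a set $U'\subset\{\psi\le s-H\}$ unrevealed. By Lemma 2.3, it suffices to bound the probability of $\mathcal A$ when only $U'$ is updated during the remaining time $t$.

Every revealed cluster contains a site $z$ with $\psi(z)>s-H$. By (5.1), all revealed clusters have diameter less than $2r$, except with probability $2n^{-8}$. These clusters never change afterwards.

Every other cluster lies in $U'$. There the censored process is the dynamics of $\pi_{U'}$, and it is dominated by $X^{U'}$. This proves (5.2).

**Step 3: conclusion.** We have $\Phi(s,\cdot)=0$ for $s\le0$. Iterating (5.2) gives $\Phi(3n,t_0)\le n^{-6}$, where by (4.3)
$$t_0=\lceil3n/H\rceil\,t_*\le CnHL\log^2n\le Cn^2\log^4n.$$
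Apply Lemma 2.4 with $\nu$ the law of $X^U_{t_0}$. Under the monotone coupling, all initial states have coalesced by time $t_0+t_1$ with probability $1-o(1)$. Thus for large $n$,
$$\mathsf T(n)\le Cn^2\log^4n+C\log n\cdot\mathsf T\big(5\lceil\log^2n\rceil\big).\tag{5.3}$$
Induction on $n$ now gives $\mathsf T(n)\le C'n^2\log^4n$, since under the induction hypothesis the last term is at most $C'$ times a polylogarithm. ∎

### Lower bound

As in [BM], we use a coarse-grained area as a test function. We combine it with Davies' method of exponential weights. Let $\pi=\pi_{\Lambda_n}$, and let $\pi^+$ be the measure with plus boundary condition. Then $\pi^+\le e^{16\beta n}\pi$.

Let $k=2\lceil C_0\log n\rceil$, with $C_0$ large. Place $N\asymp n^2/k^2$ blocks of side $k$ so that the concentric squares of side $3k$ are disjoint and lie in $\Lambda_n$. Let $F$ count the blocks that are crossed from left to right by a plus path.

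In the Edwards–Sokal coupling, call a block *regular* if each of its four halves (top, bottom, left, right) is crossed lengthwise by an open path. By (E1), a block is irregular with probability at most $n^{-3}$, conditionally on the edges outside its larger square. So the probability of at least $n$ irregular blocks is at most $n^{-n}$.

In a regular block the four crossings have the same spin. Two disjoint crossings run in each direction, so no single spin flip in that block changes $F$. Hence
$$\Omega_0=\Big\{\sum_x(\nabla_xF)^2\le nk^2\Big\}\quad\text{satisfies}\quad\pi(\Omega_0^c)\le n^{-n}.$$
By (4.1), $\pi(F=0)\to1$. By (4.1), regularity and spin-flip symmetry, $\pi^+(F=N)\to1$.

Let $c_x\le1$ be the flip rates, and let $\sigma^x$ be $\sigma$ flipped at $x$. For $0<\eta\le1$ and $g$ supported on $\Omega_0$, reversibility gives
$$\begin{aligned}\langle g,e^{\eta F}\mathcal Le^{-\eta F}g\rangle_\pi&=\langle g,\mathcal Lg\rangle_\pi+\sum_{\sigma,x}\pi(\sigma)c_x(\sigma)g(\sigma)g(\sigma^x)\big(\cosh(\eta\nabla_xF)-1\big)\\&\le\eta^2nk^2\langle g,g\rangle_\pi .\end{aligned}$$
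So the semigroup $\tilde P_t$ killed outside $\Omega_0$ satisfies
$$\langle\mathbf 1_{F=N},\tilde P_t\mathbf 1_{F=0}\rangle_\pi\le\exp(-\eta N+\eta^2nk^2t).$$
Take $\eta=40\beta n/N$ and $t=N/(2\eta nk^2)\asymp n^2/\log^6n$. The right side is then $e^{-20\beta n}$.

The stationary chain visits $\Omega_0^c$ by time $t$ with probability at most $(1+n^2t)n^{-n}$. Hence the chain started from $\pi^+$ has $F=0$ at time $t$ with probability at most
$$o(1)+e^{16\beta n}\big(e^{-20\beta n}+(1+n^2t)n^{-n}\big)=o(1).$$
Thus $t_{\rm mix}\ge t$ for large $n$. ∎

## 6. Proof of Theorem 3

Put $Q=\sqrt q$, $p=Q/(1+Q)$, $\bar p=1-p$ and $\kappa=q+2Q$. Write $\omega_e\in\{0,1\}$ for the state of an edge. A configuration has weight $Q^{\#\text{open edges}}\,q^{\#\text{components}}$. Given the other edges, an edge is open with probability $p$ if its endpoints are otherwise connected, and with probability $\bar p$ if they are not.

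### Local identities

**Lemma 6.1.** *On any finite graph, each of the following has conditional mean zero given all edges other than those named.*

*(i) For edges $s=aw$ and $t=wb$,*
$$(q-1)\big(\mathbf 1_{a\leftrightarrow b}+J-1\big)-\kappa(\omega_s+\omega_t-1),$$
*where $J$ is the indicator that some open cycle contains exactly one of $s,t$.*

*(ii) For the two edges $s,t$ at a vertex of degree two, $\omega_s-\omega_t$.*

*(iii) For an edge $e=xy$, $\ (q-1)\mathbf 1_{x\leftrightarrow y}-(q+Q)\omega_e+1$.*

*Proof.* In (i), the conditional means depend only on which of $a,b,w$ are connected without using $s,t$:

| Connected | $\mathbf 1_{a\leftrightarrow b}$ | $J$ | $\omega_s+\omega_t$ |
|---|---|---|---|
| none | $\bar p^2$ | $0$ | $2\bar p$ |
| all three | $1$ | $1-\bar p^2$ | $2p$ |
| only $a,b$ | $1$ | $0$ | $1$ |
| only $a,w$, or only $b,w$ | $\bar p$ | $p$ | $1$ |

Every row gives zero, since $(q-1)(1-\bar p^2)=\kappa(2p-1)$.

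In (ii), the two states with exactly one open edge have equal weight.

In (iii), the conditional mean is $q-(q+Q)p=0$ if $x,y$ are otherwise connected, and $1-(1+Q)\bar p=0$ if they are not. ∎

### Sweeping a corridor

Let $\ell=C_1n$, with $C_1$ a large integer chosen below. Consider the subgraph of $\mathbb Z^2$ induced by
$$R=\{x:|x_1-x_2|\le2n,\ -2\ell\le x_1+x_2\le2n+1\}\supset\Lambda_n .$$
The *level* of $x$ is $x_1+x_2$, so each edge at $x$ goes one level up or down. The *side vertices* are those with $|x_1-x_2|=2n$. By parity, the top level has none.

The edges between the two lowest levels form a path $Z$ with $4n$ edges. Let $\phi$ be the free measure on $R$ conditioned on $Z$ being open, and let $\mathcal L$ be the generator of its dynamics.

**Lemma 6.2.** *For increasing $f$, we have $f(\oplus)-\phi(f)\le Cn^3\log n\,\|\mathcal Lf\|_\infty$.*

*Proof.* Put $\delta=\|\mathcal Lf\|_\infty$. Let $S$ consist of all vertices of level at most $j$ and some vertices of level $j+1$, where $-2\ell<j\le2n$. Put $D=R\setminus S$. Let $\mu$ be $\phi$ conditioned on all down edges of vertices of $S$ being open. Then $S$ is connected by open edges, and the random edges are the down edges of vertices of $D$.

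Let $M$ be an expression from Lemma 6.1 whose named edges are random. Given all other edges, finite energy bounds the oscillation of $f$ by $C$ times the conditional mean of $\sum_{e\text{ named}}\nabla_ef$. With Lemma 2.1 this gives
$$|\operatorname{Cov}_\mu(f,M)|\le C\delta.\tag{6.1}$$

Write $M_w^\downarrow$ and $M_w^\uparrow$ for expression (i) applied to the two down edges and the two up edges of $w$. Both contain the same indicator $J_w$, namely that an open cycle uses one down edge and one up edge at $w$. Let $W$ be the set of vertices that have two upper neighbours, both in $D$. Define
$$\Sigma=\sum_{\substack{w\in D\\ \text{not side}}}M^\downarrow_w-\sum_{w\in W}M^\uparrow_w-\kappa\sum_{\substack{w\in D\\ \text{side}}}\big(\omega_{\mathrm{down}(w)}-\omega_{\mathrm{up}(w)}\big).$$
This is a sum of $O(n^2)$ terms obeying (6.1). We collect its nonconstant parts.

*Cycle terms.* For $w\in D$ they cancel, except on the top level, where $J_w=0$. What remains is $-(q-1)\sum_{x\in W\cap S}J_x$.

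*Edge terms.* A random edge receives coefficient $-\kappa$ from its upper endpoint. It receives $+\kappa$ from its lower endpoint unless that endpoint lies in $S\setminus W$. What remains is $-\kappa\sum_{e\in E_0}\omega_e$, where $E_0$ is the set of edges from $S\setminus W$ to $D$.

*Connection terms.* These are indexed by pairs $\{a,b\}$ of consecutive vertices on one level.

- If $a,b\in S$, the term is constant.
- If $a,b\in D$, the contributions of their common upper and lower neighbours cancel. The exception is the top level, where $-(q-1)\mathbf 1_{a\leftrightarrow b}$ remains.
- If $a\in D$ and $b\in S$, there is no term on the top level. Below it, the term is $(q-1)\mathbf 1_{a\leftrightarrow x}$, where $x\in S$ is the common lower neighbour. The edge $e=xa$ lies in $E_0$, and distinct pairs give distinct edges.

For each pair of the last kind below the top level, subtract expression (iii) for $e$ from $\Sigma$. This replaces $(q-1)\mathbf 1_{a\leftrightarrow x}-\kappa\omega_e$ by $-Q\omega_e-1$. The resulting sum $\Sigma'$ satisfies
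$$-\Sigma'=(q-1)\sum_{x\in W\cap S}J_x+Q\sum_{e\in E_0}\omega_e+(\text{an increasing function}).$$
Again all terms have the same sign. By FKG and (6.1),
$$\sum_{x\in W\cap S}\operatorname{Cov}_\mu(f,J_x)+\sum_{e\in E_0}\operatorname{Cov}_\mu(f,\omega_e)\le Cn^2\delta.\tag{6.2}$$

Next let $e=xy$ be an up edge of a vertex $x\in W$ of level $j$. Conditioning on $\omega_e$ and using FKG and monotonicity,
$$\begin{aligned}\operatorname{Cov}_\mu(f,J_x)&\ge\operatorname{Cov}_\mu(f,\omega_e)\big[\mu(J_x\mid\omega_e=1)-\mu(J_x\mid\omega_e=0)\big]\\&\ge\operatorname{Cov}_\mu(f,\omega_e)\,\mu(\nabla_eJ_x\mid\omega_e=0).\end{aligned}$$
The edge $e$ is pivotal for $J_x$ if the other up edge of $x$ is closed and an open path avoiding $x$ joins $y$ to level $j$. Such a path needs one edge, or three if $y$ is a side vertex. By finite energy, the last factor is at least $c$. So (6.2) yields
$$\sum_{\substack{y\in D\\ \text{of level }j+1}}\ \sum_{e\text{ down from }y}\operatorname{Cov}_\mu(f,\omega_e)\le Cn^2\delta.\tag{6.3}$$

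Adding $y$ to $S$ increases $\mu(f)$ by at most $C\operatorname{Cov}_\mu(f,\prod_e\omega_e)$, where the product is over the down edges of $y$. Since $\sum_e\omega_e-\prod_e\omega_e$ is increasing, this is at most $C$ times the inner sum in (6.3).

As in Section 3, always add the cheapest remaining vertex of level $j+1$. A level then costs at most $Cn^2\log n\,\delta$, and there are $O(n)$ levels. ∎

### Conclusion

By Lemmas 6.2 and 2.2(a), the corridor dynamics started from $\oplus$ is within $1/10$ of $\phi$ in total variation at a time $t_0\le Cn^3\log n$.

Let $U$ be a set of edges of $\Lambda_n$, and let $\nu$ be the marginal of $\phi$ on $U$. It is a mixture of random-cluster measures on $U$ with various boundary conditions. Each of these has increasing density with respect to the free measure $\pi_U$, so $\nu$ does too.

For $q>4$, the critical infinite-volume free measure connects a given vertex to distance $k$ with probability at most $Ce^{-ck}$ [DGHMT]. By domination the same holds for every finite free measure. Conditioning on $Z$ being open costs a factor of at most $(1+Q)^{4n}$. So for large $C_1$,
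$$\phi(Z\leftrightarrow\Lambda_n)\le(1+Q)^{4n}\,Cn\,e^{-c\ell}\le e^{-n}.$$
Given the cluster of $Z$, the remaining edges have a free measure. Hence for large $n$,
$$\nu(\mathcal A)\le e^{-n}+Cn^2e^{-cr}\le n^{-6}.$$

The dynamics of $\pi_U$, from any initial state, is dominated by the corridor dynamics started from $\oplus$. So with probability at least $9/10$, all its trajectories lie between $\ominus$ and a sample of $\nu$ at time $t_0$. Lemma 2.4 gives
$$\mathsf T(n)\le Cn^3\log n+C\log n\cdot\mathsf T\big(5\lceil\log^2n\rceil\big).$$
As after (5.3), it follows that $\mathsf T(n)\le Cn^3\log n$.

Under the wired condition on $\Lambda_n$, the edges along the boundary evolve independently of everything else. Planar duality identifies the dynamics of the other edges with the free critical dynamics on a copy of $\Lambda_{n-1}$. This proves the wired case.

Finally, on a graph with $m$ edges, the Swendsen–Wang spectral gap is at least $c/m$ times the gap of the continuous-time random-cluster dynamics [U]. This also applies to a monochromatic boundary, by contracting it to one vertex [GL2, §2]. So the Swendsen–Wang gap is at least $c/(n^5\log n)$. Its spectrum is nonnegative, and every Potts configuration has probability at least $e^{-Cn^2}$. It therefore mixes in $O(n^7\log n)$ steps. ∎

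## 7. What remains open

Theorem 1 determines the mixing exponent. It does not remove the logarithms, prove convergence to mean-curvature flow, or give the conjectured spectral gap of order $1/n$. In Theorem 3 the exponent $3$ is presumably not optimal. The missing input for the argument of Section 5 is an analogue of Lemma 4.1 for tilted order–disorder interfaces.
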